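\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{comm}[theorem]{Comment}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ls}{\mathscr L}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Xc}{\mathcal X}
\newcommand{\dd}{\mathfrak d}

\title{Classification of the singular solutions of the 2D Keller-Segel system}
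\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe every nonnegative solution of the two dimensional parabolic-elliptic Keller-Segel system that blows up at a finite time $T$. The data are only assumed integrable, and no symmetry is imposed. Near each blowup point the solution is a sum of $N\geq1$ collapsing stationary states. Their positions converge in parabolic variables, and we determine their scales up to a factor $1+o(1)$. For $N=1$ the scale always obeys the law $\lambda\sim2e^{-\frac{2+\gamma}2}\sqrt{T-t}\,e^{-\sqrt{|\ln(T-t)|/2}}$, which was known for well-prepared data and for radial data. In particular this law holds for all data of mass $8\pi<M\leq16\pi$. The range is optimal: for each $N\geq2$ and each mass in $(8\pi N,8\pi(N+1)]$ we obtain a solution in which $N$ stationary states collide. We also prove that the blowup time is continuous in $L^1$.
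\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Keller-Segel system}
We study the model of chemotactic aggregation
\begin{equation}\label{KS}
\pa_tu=\Delta u-\nabla\cdot(u\nabla\Phi_u),\qquad \Phi_u=-\frac1{2\pi}\ln|\cdot|*u,\qquad x\in\R^2,
\end{equation}
with data $0\leq u_0\in L^1(\R^2)$ of mass $M=\int u_0>0$. Only the field $\nabla\Phi_u=-\frac1{2\pi}K*u$, with $K(x)=x/|x|^2$, enters the equation. We take the following facts from \cite{Wei} and \cite[Section 2]{BC2}. There is a unique maximal mild solution $u\in C([0,T),L^1)$. It conserves mass, and it is smooth, positive and bounded for $t$ in compact subsets of $(0,T)$. On compact subsets of $[0,T)$ it depends continuously on $u_0$ in $L^1$. Finally, $T<\infty$ if and only if $M>8\pi$, and then $\|u(t)\|_{L^\infty}\to\infty$. The threshold $8\pi$ is the mass of the stationary states
$$U_{\lambda,\xi}(x)=\frac1{\lambda^2}U\Big(\frac{x-\xi}\lambda\Big),\qquad U(x)=\frac8{(1+|x|^2)^2},\qquad U_\lambda=U_{\lambda,0}.$$
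The blowup set $\Sc$ consists of the points $X$ such that $u$ is unbounded near $(X,T)$.

Solutions that collapse one stationary state were found by Herrero-Vel\'azquez \cite{HV}. Their stability was studied formally in \cite{V02} and proved in the radial class by Rapha\"el-Schweyer \cite{RS}. Collot-Ghoul-Masmoudi-Nguyen \cite{CGMN} then constructed an open set of nonradial data, close to a concentrated stationary state, for which
\begin{equation}\label{law1}
\lambda(t)=2e^{-\frac{2+\gamma}2}\sqrt{T-t}\;e^{-\sqrt{\frac{|\ln(T-t)|}2}}\,(1+o(1)),
\end{equation}
where $\gamma$ is the Euler constant. Buseghin-D\'avila-del Pino-Musso \cite{BDPM} produced this behaviour at several points simultaneously. Mizoguchi \cite{Miz} proved that all nonnegative radial blowup solutions follow it, see also \cite{BC2}. That proof uses comparison and intersection arguments for the partial mass, which have no nonradial counterpart.

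Without symmetry, stationary states can also collide. This was predicted by Seki-Sugiyama-Vel\'azquez \cite{SSV}. A symmetric collision of two of them was constructed in \cite{CGMN2}, with a scale determined up to a bounded factor. For general solutions, the known description is at the level of measures, and is due to Suzuki \cite{Suz1,Suz2} and Chen-Li-Wang \cite{CLW}. Each blowup point absorbs a mass $8\pi N$, and along subsequences the parabolic rescalings of $u$ tend to $N$ Dirac masses placed at a critical point of a renormalised energy. This gives neither the profile nor the rate, and uniqueness of the limit configuration is left open in \cite{CLW}. The problem of classifying all blowup dynamics goes back to Vel\'azquez, see the discussion in \cite{CGMN2}. Its infinite time analogue at mass $8\pi$ was recently solved by Buseghin-Collot \cite{BC1}.

\subsection{Statement of the results}
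Let $\mathcal C_N$ be the set of $N$-tuples $a=(a_1,\dots,a_N)$ of distinct points of $\R^2$. For $a\in\mathcal C_N$ we set
$$\Wc(a)=\frac14\sum_j|a_j|^2-4\sum_{j<k}\ln|a_j-a_k|,\qquad V_a(z)=\frac{|z|^2}4-4\sum_j\ln|z-a_j|,$$
and $\omega_j(a)=\lim_{z\to a_j}|z-a_j|^4e^{V_a(z)}$. The rate is governed by the number
\begin{equation}\label{defGamma}
\Gamma(a)=\frac2\pi\inf_h\frac{\int_{\R^2}|\nabla h|^2e^{V_a}dz}{\sum_j\omega_j(a)h(a_j)^2},
\end{equation}
where $h\in C_c^\infty(\R^2)$ is constant near each $a_j$. We call a critical point of $\Wc$ \emph{nondegenerate} if the kernel of the Hessian is the tangent space to its orbit under rotations.

\begin{theorem}[Classification of blowup solutions]\label{th1}
Let $0\leq u_0\in L^1(\R^2)$ have mass $M>8\pi$. Then $\Sc$ is finite and nonempty, and for $t$ close to $T$ and $\tau=|\ln(T-t)|$,
$$u(t)=\sum_{X\in\Sc}\sum_{j=1}^{N(X)}U_{\lambda_j(t),\,x_j(t)}+\tilde u(t),\qquad x_j(t)=X+\sqrt{T-t}\;a_j(\tau).$$
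The parameters $N\geq1$, $\lambda_j$ and $a$ depend on $X$, and the following holds at each $X\in\Sc$.
\begin{itemize}
\item \emph{(Convergence of the configuration)} $a(\tau)$ converges to a critical point $a^*\in\mathcal C_N$ of $\Wc$.
\item \emph{(Law for the scales)} We have $\Gamma(a(\tau))\to\Gamma(a^*)>0$, and there are constants $C_j(a^*)>0$, depending only on $a^*$, such that for any fixed large $\tau_0$,
\begin{equation}\label{lawgen}
\lambda_j(t)=C_j(a^*)\sqrt{T-t}\,\exp\Big(-\Big(\int_{\tau_0}^\tau\Gamma(a(s))ds\Big)^{1/2}\Big)(1+o(1)).
\end{equation}
If $a^*$ is nondegenerate, which is always the case for $N\leq2$, then
\begin{equation}\label{lawpure}
\lambda_j(t)=C_j(a^*)\sqrt{T-t}\;e^{-\sqrt{\Gamma(a^*)|\ln(T-t)|}}\,(1+o(1)).
\end{equation}
For $N=1$ this is the law \eqref{law1}.
\item \emph{(Convergence of the remainder)} $\tilde u(t)$ converges in $L^1(\R^2)$ to a function $u^*>0$, and for $r>0$ small, $\lambda_1(t)^2\|\tilde u(t)\|_{L^\infty(B(X,r))}\to0$.
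\end{itemize}
\end{theorem}

Let $\mathcal D$ be the set of nonnegative data with $M>8\pi$, with the $L^1$ distance. Let $\mathcal O\subset\mathcal D$ be the set of data for which $\Sc$ is a single point $X(u_0)$ with $N=1$. These are exactly the data that collapse one stationary state, and they do so with the law \eqref{law1}.

\begin{theorem}[Universality and stability]\label{th2}
The set $\mathcal O$ contains every $u_0\in\mathcal D$ with $M\leq16\pi$. It is open in $\mathcal D$, and $X$ is continuous on it. The blowup time $T$ is continuous on all of $\mathcal D$.
\end{theorem}

\begin{theorem}[Collisions of any multiplicity]\label{th3}
Let $N\geq2$ and $8\pi N<M\leq8\pi(N+1)$. There is a nonnegative $u_0\in C_c^\infty(\R^2)$ of mass $M$ for which $\Sc=\{0\}$ and $N(0)=N$. The configuration $a^*$ is a regular $N$-gon of radius $2\sqrt{N-1}$, and \eqref{lawpure} holds.
\end{theorem}

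\begin{remark}
By Theorem \ref{th3}, the first assertion of Theorem \ref{th2} fails at every mass above $16\pi$. Nonnegativity cannot be removed from Theorem \ref{th1}, since \cite{CGMN} gives sign-changing solutions with other rates. Accordingly, we do not recover the stability under sign-changing perturbations proved there. We also do not decide which critical configurations occur, apart from the regular polygons.
\end{remark}

\begin{comm}[Method and its sources]
We never linearise the flow around a stationary state. We follow finitely many moments of the solution, and use the free energy to evaluate the quadratic terms in their equations. Several ingredients come from earlier work. The symmetrised weak formulation and $\epsilon$-regularity are due to Senba-Suzuki \cite{SS}. The qualitative results of Subsection \ref{sec21} are those of \cite{Suz1,Suz2,CLW}, and we include short proofs. The matching with an outer linear problem around the Dirac masses appears in \cite{SSV,CGMN2}. The argument that a neutral mode dominates is in the style of \cite{FK,MZ}. The dissipation of the free energy is used in \cite{BC1} to produce the stationary state at critical mass; here we need a quantitative version at supercritical mass. The idea that a collision separates two stable behaviours, on which Theorem \ref{th3} rests, was put forward in \cite{CGMN2}.
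\end{comm}

\noindent\textbf{Notations.} We write $A\lesssim B$ for $A\leq CB$, and $A\approx B$ when $A\lesssim B\lesssim A$. Constants may depend on the solution but not on time. We set $\la z\ra=\sqrt{1+|z|^2}$, and $\la\psi,\varsigma\ra=\int\psi\,d\varsigma$ for a measure $\varsigma$. Vague convergence means convergence against $C_c(\R^2)$.

\subsection{Strategy of the proof}
\emph{Moments in the parabolic zone.} In parabolic variables the solution is close to $8\pi\sum\delta_{a_k}$. Away from the poles $a_k$ it is driven by the adjoint of $\Delta+\nabla V_a\cdot\nabla$. This operator has $N$ eigenfunctions $h_j$ with eigenvalue $0$ and $N$ eigenfunctions $g_j$ with eigenvalue $1$. The corresponding moments $\mu_j,\kappa_j$ of the perturbation solve $\mu'=0$ and $\kappa'=\kappa$, up to quadratic terms (Section \ref{sec2}).

\emph{The role of positivity.} The function $h_j-g_j$ is positive and behaves like $|z-a_j|^2/4$ near $a_j$. Since $u\geq0$, the $2N$ moments control the whole local second moment of the solution. This replaces a spectral gap estimate. We deduce that $\e^2=|\mu|$ dominates all other quantities and varies slowly (Section \ref{sec3}).

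\emph{The inner zone.} The localised free energy dissipates at most $\e^{2-\sigma}$ per unit time, for any $\sigma>0$. A stability inequality, proved in the Appendix, then shows that the solution is very close to stationary states $U_{\nu_k}$ on time average. The quadratic terms can now be computed. For $N=1$ we get, to the accuracy needed,
$$\mu'=-2\pi\nu^2,\qquad\mu=2\pi\nu^2\Big(\ln\frac4{\nu^2}-\gamma-1\Big),$$
which integrates to \eqref{law1}. For $N\geq2$ we get a cooperative system, whose Perron-Frobenius eigenvalue gives $\Gamma$ (Section \ref{sec4}).

Theorems \ref{th2} and \ref{th3} are proved in Section \ref{sec5}.

\section{Linear analysis in the parabolic zone}\label{sec2}

\subsection{Concentration and parabolic variables}\label{sec21}
If $\psi\in C^2$ is bounded together with its derivatives, symmetrisation gives
\begin{equation}\label{weak}
\frac d{dt}\int\psi u=\mathcal R_\psi(u):=\int\Delta\psi\,u-\frac1{4\pi}\iint H_\psi(x,x')u(x)u(x'),
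\end{equation}
where $H_\psi(x,x')=(\nabla\psi(x)-\nabla\psi(x'))\cdot K(x-x')$. In particular
\begin{equation}\label{lip}
\Big|\frac d{dt}\int\psi u\Big|\leq C(M)\|\nabla^2\psi\|_{L^\infty}.
\end{equation}
Hence $u(t)$ is tight and converges to a measure $u(T)$ of mass $M$.

We shall use a local virial identity. Let $\psi$ be $|x-x_1|^2$ times a cut-off that equals $1$ near $x_1$ and varies only on a closed annulus. Then $H_\psi$ is bounded, vanishes at infinity, and extends continuously to the diagonal off this annulus. So, among measures of bounded mass, $\mathcal R_\psi$ is vaguely continuous at every measure that does not charge the annulus. Moreover
\begin{equation}\label{virial}
\mathcal R_\psi(\varsigma)=4m-\frac{m^2}{2\pi}\qquad\text{if }\varsigma=m\delta_{x_1}\text{ on the support of }\psi.
\end{equation}

\begin{lemma}[$\epsilon$-regularity]\label{epsreg}
There are $\epsilon_*,C>0$, depending only on an upper bound for $M$, such that if $r^2\leq t<T$ and $\int_{B(x,r)}u(t)\leq\epsilon_*$, then $u(x,t)\leq Cr^{-2}$.
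\end{lemma}

\begin{proof}
By \eqref{lip}, for $\rho=c(M,\epsilon_*)r$ the mass in $B(x,\rho)$ is at most $2\epsilon_*$ during $[t-\rho^2,t]$. On this cylinder, maximise $(\rho-\max(|x'-x|,\sqrt{t-t'}))^2u(x',t')$. Suppose that the maximum exceeds $4$. Rescaling at a maximum point gives a solution $\hat u$ with $\hat u(0,0)=1$ and $\hat u\leq4$ on $B(0,1)\times[-1,0]$, whose mass in $B(0,1)$ is at most $2\epsilon_*$. Then $|\nabla\Phi_{\hat u}|\leq C(M)$ on $B(0,\frac12)\times[-1,0]$. The local $L^1$-$L^\infty$ estimate for $\pa_t\hat u=\Delta\hat u-\nabla\Phi_{\hat u}\cdot\nabla\hat u+\hat u^2$ gives $1\leq C(M)\epsilon_*$, which is false for small $\epsilon_*$. So $u(x,t)\leq4\rho^{-2}$.
\end{proof}

Given $X\in\Sc$, we use the parabolic variables
\begin{equation}\label{eqw}
u(x,t)=\frac{w(z,\tau)}{T-t},\quad z=\frac{x-X}{\sqrt{T-t}},\quad\tau=-\ln(T-t),\qquad\pa_\tau w=\nabla\cdot\Big(\nabla w-w\nabla\Phi_w-\frac z2w\Big).
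\end{equation}
Identity \eqref{weak} holds for $w$ with the extra term $\int\frac z2\cdot\nabla\psi\,w$.

\begin{proposition}[Quantisation, \cite{Suz1,Suz2,CLW}]\label{quant}
The set $\Sc$ is finite and nonempty, and $u(T)=\sum_{X\in\Sc}8\pi N(X)\delta_X+u^*$ with integers $N(X)\geq1$. Off $\Sc$, $u(t)\to u^*>0$ locally uniformly. For $X\in\Sc$, we have $u\geq c>0$ near $(X,T)$. The vague limit points of $w(\tau)$ are of the form $8\pi\sum_{j=1}^N\delta_{a_j}$, with $a$ in a compact set $\Kc_0\subset\mathcal C_N$.
\end{proposition}

\begin{proof}
By Lemma \ref{epsreg} and tightness, $u$ is bounded near infinity, and near every point where $u(T)$ has no atom of mass at least $\epsilon_*$. So $\Sc$ is the set of atoms of $u(T)$, and it is finite and nonempty. Off $\Sc$, parabolic regularity and the strong maximum principle give a continuous density $u^*>0$. Thus $u\geq c$ on a small circle around $X$ for $T/2\leq t<T$. Since $\pa_tu-\Delta u+\nabla\Phi_u\cdot\nabla u\geq0$, the same holds inside the circle, for a smaller $c$.

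Let $r_n\to0$. By \eqref{lip}, along a subsequence $u_n=r_n^2u(X+r_nx,T+r_n^2t)$ converges vaguely, locally uniformly in $t\leq0$, to measures $\varsigma_t$, with $\varsigma_0=u(T)(\{X\})\delta_0$. Also by \eqref{lip}, all the $\varsigma_t$ have the same mass, and the closed set $\Sigma=\{(x,t):\varsigma_t(\{x\})\geq\epsilon_*\}$ lies in $\{|x|\leq C\sqrt{-t}\}$. Its time slices are finite. Off $\Sigma$ the $u_n$ are locally bounded, so there $\varsigma_t$ has a density which solves a linear parabolic equation with locally bounded coefficients. This density is nonnegative and vanishes at $t=0$. By the strong maximum principle it vanishes for $|x|>C\sqrt{-t}$, and then on the whole complement of $\Sigma$, whose time slices are connected.

So $\varsigma_t$ is carried by $\Sigma$. Let $(x_1,t_1)\in\Sigma$ with $t_1<0$, and take $\psi$ as in \eqref{virial} with small support. For $t$ near $t_1$ the annulus does not meet $\Sigma$, so $\la\psi,\varsigma_t\ra$ is $C^1$ with derivative $\mathcal R_\psi(\varsigma_t)$. This function is nonnegative and vanishes at $t_1$. By \eqref{virial} the atom has mass $8\pi$. Taking $t_1=-1$ gives the form of the limit points of $w$. They form a vaguely compact set and have no atom larger than $8\pi$, so $\Kc_0$ is compact in $\mathcal C_N$.
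\end{proof}

From now on, until the end of Section \ref{sec4}, $X\in\Sc$ is fixed and $\tau$ is large. Choose $r_0\leq\frac18$ such that $|a_j-a_k|\geq10r_0$ on $\Kc_0$. Let $\chi$ be the fourth power of a smooth radial cut-off that equals $1$ on $B(0,r_0)$ and is supported in $B(0,2r_0)$. We write $\chi_k=\chi(\cdot-a_k)$. If $w$ is vaguely close to $8\pi\sum\delta_{\bar a_k}$, the map $\xi\mapsto\int(z-\xi)\chi(z-\xi)w\,dz$ is $C^1$ close to $8\pi(\bar a_k-\xi)$ on $B(\bar a_k,r_0/2)$, so it has a unique zero there. This defines a $C^1$ curve $a(\tau)$, approaching $\Kc_0$, such that
\begin{equation}\label{centre}
f_k(y,\tau):=\chi(y)w(a_k+y,\tau)\qquad\text{satisfies}\qquad\int yf_k\,dy=0.
\end{equation}
With $d(z)=\min(1,\min_k|z-a_k|)$, we set
$$\tilde w=w-8\pi\sum_k\delta_{a_k},\qquad m_k=\int f_k-8\pi,\qquad I_k=\int|y|^2f_k,\qquad\Ic=\int d^2\la z\ra^{-4}w.$$
Then $m=(m_k)$ and $\Ic$ tend to $0$. By H\"older's inequality,
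\begin{equation}\label{far}
\int d^2\la z\ra^{-1}w\lesssim\Ic^{1/4}.
\end{equation}

\begin{lemma}[Motion of the centres]\label{centres}
We have $a'=\nabla\Wc(a)+O(|m|+\Ic^{1/4})$. Moreover $\Wc(a(\tau))$ has a limit $\Wc_*$, and
$$\eta:=|\nabla\Wc(a)|+|m|+\Ic^{1/10}\to0.$$
\end{lemma}

\begin{proof}
We differentiate \eqref{centre}, using the weak formulation with $\psi$ a component of $(z-a_k)\chi_k$. The kernel $H_\psi$ vanishes when both points lie in $B(a_k,r_0)$, or both lie outside $B(a_k,2r_0)$. Pairs with a point outside $\bigcup_lB(a_l,r_0)$ contribute $O(\Ic^{1/4})$, by \eqref{far}. For the remaining pairs the kernel is a component of $K(z-z')$. Hence
$$0=-8\pi a_k'+4\pi a_k-32\pi\sum_{l\neq k}K(a_k-a_l)+O(|m|+\Ic^{1/4}),$$
which is the first claim. It gives $\frac d{d\tau}\Wc(a)=|\nabla\Wc(a)|^2+o(1)$. So at large times $\Wc(a)$ can cross a given regular value only upwards. Regular values are dense by Sard's theorem, hence $\Wc(a)$ converges. Then $\int_\tau^{\tau+1}|\nabla\Wc(a)|^2\to0$, and $\nabla\Wc(a)\to0$ because $a$ is Lipschitz.
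\end{proof}

\subsection{The limit operator and its eigenfunctions}
To work in frames that move with the poles, we set
$$\tilde V=V_a-\sum_k\chi_k\,\nabla_{a_k}\Wc(a)\cdot(z-a_k),\qquad\Ls=\Delta+\nabla\tilde V\cdot\nabla,\qquad\Ls_0=\Delta-4K(y)\cdot\nabla.$$
Near $a_k$, with $y=z-a_k$, there is a symmetric traceless matrix $S_k$ such that
\begin{equation}\label{drift}
\nabla\tilde V=-4K(y)+\tfrac12y+S_ky+O(|y|^2).
\end{equation}
Off the poles, $\Delta\tilde V=1+O(|\nabla\Wc(a)|)$. We fix a compact neighbourhood $\Kc$ of the limit set of $a(\tau)$ on which $|a_j-a_k|\geq9r_0$ and $\Delta\tilde V\geq\frac12$. All estimates below are uniform for $a\in\Kc$.

Let $\Psi=e^{-3\tilde V/4}$ and $\varrho=(d^{-1}+|z|)^{-1}$. The function $\Psi$ is of size $d^3$ near the poles and has Gaussian decay. Let $\Xc$ be the Banach space of functions $\varphi$ such that the $C^{2,1/2}$ norm of $\varphi(z+\frac12\varrho(z)\,\cdot)$ on the unit disc is $O(\Psi(z))$. Define $\mathcal Y$ in the same way with $C^{0,1/2}$ and $\varrho^{-2}\Psi$. For $\bar a$ near $a$, the map $z\mapsto z+\sum\chi_k(z)(\bar a_k-a_k)$ identifies the spaces attached to $a$ and $\bar a$. Regularity in $a$ refers to this identification.

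\begin{lemma}[Inversion]\label{invert}
(i) The operators $\Ls$ and $\Ls-1$ are isomorphisms $\Xc\to\mathcal Y$, and they depend smoothly on $a$.

(ii) Let $\varphi\in\Xc$. Assume that near $a_k$ one has $\Ls\varphi=p|y|^2+y\cdot Sy+F$, with $p\in\R$, $S$ symmetric and traceless, and $F\in\Xc$. Then there is a constant $c$, depending continuously on the data, such that
$$\varphi=\tfrac p4|y|^4\ln|y|+c|y|^4-\tfrac14|y|^2\,y\cdot Sy+R,\qquad|\nabla^iR|\lesssim|y|^{\frac{21}5-i}\quad(i\leq2).$$
\end{lemma}

\begin{proof}
(i) We have $-\Ls\Psi=(\frac3{16}|\nabla\tilde V|^2+\frac34\Delta\tilde V)\Psi\gtrsim\varrho^{-2}\Psi$. So $\Psi$ is a barrier for both operators. Solving Dirichlet problems on an exhaustion of the punctured plane gives a solution that is $O(\Psi)$. It lies in $\Xc$ by Schauder estimates at scale $\varrho$, and it is unique by the maximum principle. The identification above is a translation near the poles and the identity far away. It leaves unchanged the unbounded parts $-4K(y)$ and $z/2$ of the drift, so the transported operators are smooth in $\bar a$ in operator norm.

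(ii) We have $\Ls_0(|y|^4\ln|y|)=4|y|^2$ and $\Ls_0(|y|^2y\cdot Sy)=-4y\cdot Sy$. By \eqref{drift}, the function $\bar\varphi=\varphi-\frac p4|y|^4\ln|y|+\frac14|y|^2y\cdot Sy$ satisfies $\bar\varphi=O(r^3)$ and $\Ls_0\bar\varphi=O(r^3)$ in scaled H\"older norms, where $r=|y|$. Its angular mean solves $\pa_r(r^{-3}\pa_r\bar\varphi^0)=O(1)$. Integrating twice gives $\bar\varphi^0=cr^4+O(r^5)$, and the continuity of $c$. Let $n(s)$ be the $L^2(\mathbb S^1)$ norm of $\bar\varphi-\bar\varphi^0$ at radius $e^s$. Then $n''-4n'-n\geq-Ce^{5s}$ weakly, and $n(-\infty)=0$. Since $\frac{21}5<2+\sqrt5$, a multiple of $e^{21s/5}$ is a supersolution, so $n\lesssim e^{21s/5}$. Interior estimates give the pointwise bounds.
\end{proof}

\begin{definition}[Admissible test functions]
A family $\psi=\psi_a$ is \emph{admissible} if
$$\psi=\sum_k\chi_k(\alpha_k+\beta_k|z-a_k|^2)+\varphi,$$
where $\alpha_k,\beta_k$ are constants, $\varphi\in\Xc$ is $C^1$ in $a$, and $\varphi=\psi^{[k]}+R$ near each $a_k$. Here $R$ is as in Lemma \ref{invert}, and
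$$\psi^{[k]}(y)=l_k|y|^4\ln|y|+c_k|y|^4+|y|^2\,y\cdot A_ky$$
has bounded coefficients, with $A_k$ symmetric and traceless.
\end{definition}

By Lemma \ref{invert}(i), there are unique functions $h_j,g_j,p_j$ with
\begin{align*}
\Ls h_j&=0,&h_j-\chi_j&\in\Xc,\\
\Ls g_j&=g_j,&g_j-\chi_j\big(1-\tfrac14|z-a_j|^2\big)&\in\Xc,\\
\Ls p_j&=-h_j,&p_j+g_j&\in\Xc.
\end{align*}
By \eqref{drift}, $(\Ls-1)(1-\frac14|y|^2)=-\frac12y\cdot S_jy+O(|y|^3)$ near $a_j$. Also $\Ls(p_j+g_j)=g_j-h_j$. So Lemma \ref{invert}(ii) shows that the three families are admissible. For $h_j$ and $g_j$ all the $l_k$ vanish, and for $p_j$ we have $l_k=-\frac1{16}\delta_{jk}$. We write $c_{jk}$ and $c_{jk}'$ for the coefficient $c_k$ of $h_j$ and of $p_j$, and we set
$$E_{jk}=\int\nabla h_j\cdot\nabla h_k\,e^{\tilde V},\qquad b_{jk}=32c'_{jk}-\tfrac32\delta_{jk},\qquad\omega=\mathrm{diag}(\omega_j).$$
The matrix $E$ is positive definite and smooth in $a$, and $b$ is continuous in $a$.

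\begin{lemma}[Positivity]\label{positive}
(i) Off the poles, $h_j>0$ and $h_j-g_j>0$.

(ii) We have $E_{jk}=-8\pi\omega_kc_{jk}$, and $E_{jk}<0$ for $j\neq k$.

(iii) The least $\tilde\Gamma$ for which $Ev=\frac\pi2\tilde\Gamma\,\omega v$ has a solution $v\neq0$ is positive and simple. One can take $v_j>0$ and $\sum\omega_jv_j^2=1$. Then $\tilde\Gamma$ and $v$ are smooth in $a$, and $\tilde\Gamma=\Gamma+O(|\nabla\Wc|)$.
\end{lemma}

\begin{proof}
Item (i) follows from the maximum principle, since $(\Ls-1)(h_j-g_j)=-h_j$. Green's formula outside small discs around the poles gives the identity in (ii). Near $a_k$, $\Ls(r^4+r^5)=5r^3+O(r^4)\geq0$. So for $j\neq k$ we have $h_j\gtrsim r^4$ there by comparison, and $c_{jk}>0$. The first assertions of (iii) now follow from the Perron-Frobenius theorem.

If $h$ is as in \eqref{defGamma}, then $h-\sum h(a_j)h_j$ is orthogonal to every $h_k$ for the form $\int|\nabla\cdot|^2e^{\tilde V}$, by Green's formula. Conversely, cutting off $h_j-\chi_j$ near the poles and near infinity approximates $h_j$ for this form. So $\tilde\Gamma$ is given by \eqref{defGamma} with $\tilde V$ in place of $V_a$. Finally $|\tilde V-V_a|\lesssim|\nabla\Wc|$.
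\end{proof}

For $N=1$ the only critical point is $a=0$, and there
$$h=\Big(1+\frac{r^2}4\Big)e^{-r^2/4},\qquad g=e^{-r^2/4},\qquad\pa_r(p+g)=\frac{r^3}4e^{-r^2/4}\Big(\ln2+\frac{1-\gamma}2-\ln r\Big).$$
The last constant is fixed by $\int_0^\infty\pa_r(p+g)dr=0$, using $\int_0^\infty se^{-s}\ln s\,ds=1-\gamma$. Hence $c_{11}=-\frac1{32}$ and $c_{11}'=\frac1{16}(\ln2+\frac{1-\gamma}2)-\frac1{64}$, so that
\begin{equation}\label{one}
\omega=v=1,\qquad\Gamma=\tfrac12,\qquad b_{11}=\ln4-\gamma-1.
\end{equation}

\subsection{Evolution of the moments}
For $\psi$ with $\nabla\psi(0)=0$ and $\nabla^2\psi(0)=0$, we set
$$\tilde H_\psi(y,y')=H_\psi(y,y')-H_\psi(y,0)-H_\psi(0,y'),\qquad\Nc(\psi,f)=-\frac1{4\pi}\iint\tilde H_\psi\,f(y)f(y').$$
We have the following bound:
\begin{equation}\label{kernel}
|\tilde H_\psi(y,y')|\lesssim A|y'|\qquad\text{if }|y'|\leq|y|\text{ and }|\nabla^2\psi(x)|\leq A|x|\text{ for }|x|\leq|y|.
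\end{equation}
Indeed, if $|y'|\geq|y|/2$, each of the three terms is $O(A|y|)$. Otherwise we use $|H_\psi(0,y')|\leq A|y'|$ and
$$H_\psi(y,y')-H_\psi(y,0)=\nabla\psi(y)\cdot(K(y-y')-K(y))-\nabla\psi(y')\cdot K(y-y').$$

\begin{lemma}[Moment identity]\label{moment}
If $\psi$ is admissible and $l=(l_k)$, then
$$\frac d{d\tau}\la\psi,\tilde w\ra=\la\Ls\psi,\tilde w\ra+\sum_k\Nc(\psi^{[k]},f_k)+O\big(\eta(\Ic+|m|)+|l||m|\Ic^{1/2}\big).$$
\end{lemma}

\begin{proof}
The function $\psi$ is $C^2$, with $\nabla\psi(a_k)=0$ and $\nabla^2\psi(a_k)=2\beta_k\mathrm{Id}$. So $\Ls\psi$ is continuous, and $H=H_\psi$ is continuous at $(a_k,a_j)$ with value $2\beta_k\delta_{jk}$. We insert $w=\tilde w+8\pi\sum\delta_{a_k}$ in the weak formulation. The two terms without $\tilde w$ equal $\pm32\pi\sum\beta_k$ and cancel. We obtain the exact identity
$$\frac d{d\tau}\la\psi,\tilde w\ra=\la\Ls\psi,\tilde w\ra+\big\la\pa_\tau\psi+\nabla(V_a-\tilde V)\cdot\nabla\psi,\tilde w\big\ra-\frac1{4\pi}\la H,\tilde w\otimes\tilde w\ra.$$

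\emph{The transport term.} We have $|a'|\lesssim\eta$, and $|\pa_\tau\varphi+\sum\chi_ka_k'\cdot\nabla\varphi|\lesssim\eta\Psi$. So the function in the second bracket is $O(\eta\la z\ra^{-4})$ away from the poles. Near $a_k$ it equals $2\beta_k(\nabla_{a_k}\Wc-a_k')\cdot y+O(\eta|y|^2)$. By \eqref{centre} the bracket is $O(\eta\Ic)$.

\emph{The quadratic term.} We split
$$\tilde w=\sum_k\tilde f_k+\sum_km_k\delta_{a_k}+w_{\rm ex},\qquad\tilde f_k=\chi_kw-(8\pi+m_k)\delta_{a_k},\qquad w_{\rm ex}=\Big(1-\sum_k\chi_k\Big)w.$$
The pair $\tilde f_k\otimes\tilde f_k$ does not see $\alpha_k+\beta_k|y|^2$, whose kernel is constant. By \eqref{kernel} it gives $\Nc(\psi^{[k]},f_k)$ up to $O(\int|y|^{6/5}f_k\int|y|f_k)=O(\Ic^{11/10})$.

By \eqref{centre}, if a function is affine up to $O(A|y|^2)$ on $B(a_k,2r_0)$, its pairing with $\tilde f_k$ is $O(A\Ic)$. For $|z'-a_k|\geq r_0$ this applies to $H(\cdot,z')$ with $A=\la z'\ra^{-1}$. Indeed, for $|y|\leq r_0/2$ we use $\nabla\psi=2\beta_ky+O(|y|^2)$ and the smoothness of $K(\cdot-z')$, and for $|y|\geq r_0/2$ we use $|H|\lesssim\la z'\ra^{-1}$. Hence $\tilde f_k\otimes w_{\rm ex}$ contributes $O(\Ic^{5/4})$, by \eqref{far}. For the same reason $\tilde f_k\otimes m_j\delta_{a_j}$ contributes $O(|m|\Ic)$ when $j\neq k$. For $j\neq k$, the field $K*\tilde f_j$ is $O(\Ic)$ in $C^1(B(a_k,2r_0))$, so $\tilde f_k\otimes\tilde f_j$ contributes $O(\Ic^2)$.

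Next, $H(a_k+y,a_k)=2\beta_k+O(|y|^2+|l_k||y|)$, so $\tilde f_k\otimes m_k\delta_{a_k}$ contributes $O(|m|\Ic+|l||m|\Ic^{1/2})$. The pairs $m_k\delta_{a_k}\otimes m_j\delta_{a_j}$ and $m_k\delta_{a_k}\otimes w_{\rm ex}$ contribute $O(|m|^2+|m|\Ic)$. Finally $|H(z,z')|\lesssim\la z\ra^{-4}\la z'\ra^{-1}$ for $|z|\leq|z'|$, so $w_{\rm ex}\otimes w_{\rm ex}$ contributes $O(\Ic^{5/4})$.
\end{proof}

\section{Dominance of the neutral modes}\label{sec3}

We introduce the moments
$$\mu_j=\la h_j,\tilde w\ra,\qquad\kappa_j=\la g_j,\tilde w\ra,\qquad\theta_j=\la p_j,\tilde w\ra.$$
Lemma \ref{positive}(i) and $w\geq0$ give, for every $R$,
\begin{equation}\label{sign}
\mu_j-\kappa_j=\int(h_j-g_j)w\geq0,\qquad\int_{|z|\leq2R}d^2w\leq C(R)(|\mu|+|\kappa|).
\end{equation}

To handle the far away zone, let $\Tc=\int\psi w$, where $\psi$ is $|z|^{-4}$ times a cut-off that vanishes for $|z|\leq R$ and equals $1$ for $|z|\geq2R$. For $|z'|\leq|z|$, distinguishing whether or not $|z'|\geq|z|/2$, one finds $|H_\psi(z,z')|\lesssim|z|^{-6}1_{|z|\geq R}+|z'|^{-6}1_{|z'|\geq R}$, uniformly in $R$. Also $\frac z2\cdot\nabla\psi=-2\psi$ for $|z|\geq2R$. So for a large fixed $R$,
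\begin{equation}\label{tail}
\Tc'\leq-\tfrac32\Tc+C_1(|\mu|+|\kappa|).
\end{equation}
Since $m_j=\mu_j+O(\Ic)$, we get from \eqref{sign}
\begin{equation}\label{defZ}
\Ic+|m|\lesssim Z:=|\mu|+|\kappa|+\Tc.
\end{equation}

At this stage nothing is known about the shape of $f_k$. We control the quadratic terms by
$$Q=\sum_kQ_k,\qquad Q_k=\iint\frac{\det(y,y')^2}{|y-y'|^2}f_k(y)f_k(y')\lesssim\Ic.$$

\begin{lemma}[An algebraic identity]\label{algebra}
We have $\Nc(|y|^4,f_k)=\frac2\pi Q_k$. For any symmetric matrix $A$, $|\Nc(|y|^2y\cdot Ay,f_k)|\lesssim|A|\sqrt{Q_k\Ic}$.
\end{lemma}

\begin{proof}
Write $y=se+pe^\perp$ and $y'=s'e+pe^\perp$ with $|e|=1$. Then $p^2$ is the kernel of $Q_k$, and $H_\psi=(\pa_e\psi(y)-\pa_e\psi(y'))/(s-s')$. For $\psi=|y|^4$ we get $H_\psi=4(s^2+ss'+s'^2+p^2)$, so $\tilde H_\psi=4y\cdot y'-8p^2$. For $\psi=|y|^2y\cdot Ay$ we get
$$H_\psi=4(e\cdot Ae)(s^2+ss'+s'^2)+O(|A||p|(|y|+|y'|)),\qquad H_\psi(y,0)=4y\cdot Ay.$$
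So $\tilde H_\psi=4y\cdot Ay'+O(|A||p|(|y|+|y'|))$. The bilinear terms integrate to zero by \eqref{centre}, and we conclude by the Cauchy-Schwarz inequality.
\end{proof}

The next lemma does not use that $T$ is the blowup time. It holds for any nonnegative solution of \eqref{eqw} of mass at most $M+1$ whose centres satisfy \eqref{centre} and lie in $\Kc$.

\begin{lemma}[Evolution over a unit time]\label{step}
Let $s\leq1$ and assume $\eta\leq\bar\eta$ on $[\tau,\tau+s]$. Then $Z(\tau+s)\lesssim Z(\tau)$ and, as $\bar\eta\to0$,
$$\int_\tau^{\tau+s}Q+|\mu(\tau+s)-\mu(\tau)|+|\kappa(\tau+s)-e^s\kappa(\tau)|=o(1)Z(\tau).$$
\end{lemma}

\begin{proof}
Lemmas \ref{moment} and \ref{algebra} give
\begin{equation}\label{rough}
|\mu'|+|\kappa'-\kappa|\lesssim\sqrt{QZ}+\eta Z\lesssim Z.
\end{equation}
With \eqref{tail} and Gronwall's lemma, this proves the first claim.

For small $\delta>0$, consider the admissible function $\psi_\delta=-\sum_k\chi_k|z-a_k|^4\ln(|z-a_k|^2+\delta^2)$. We have $\psi_\delta^{[k]}=2|\ln\delta||y|^4$. For radial $F$,
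\begin{equation}\label{six}
\Ls_0(r^4F)=r^4\big(F''+\tfrac5rF'\big).
\end{equation}
With \eqref{drift}, this gives $|\psi_\delta|+|\Ls\psi_\delta|\leq Cd^2$, where $C$ does not depend on $\delta$. Hence
$$\frac4\pi|\ln\delta|\,Q\leq\frac d{d\tau}\int\psi_\delta w+CZ+C(\delta)\bar\eta Z.$$
We integrate in time, and choose first $\delta$ and then $\bar\eta$ small. This gives $\int Q=o(1)Z(\tau)$, and \eqref{rough} gives the rest.
\end{proof}

\begin{proposition}[The neutral modes dominate]\label{neutral}
For large $\tau$, $\e:=|\mu|^{1/2}$ is positive. It tends to $0$, satisfies $|\e'|\lesssim\e$, and $\e(\tau+s)/\e(\tau)\to1$ locally uniformly in $s$. Moreover
\begin{equation}\label{sizes}
\Ic+|m|\lesssim\e^2,\qquad|\kappa|+|\theta|+\int d^3\la z\ra^{-5}w=o(\e^2),\qquad I_j=4\mu_j+o(\e^2).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1} \emph{The tail.} Let $A=|\mu|+|\kappa|$. By Lemma \ref{step} and \eqref{tail}, for integers $n\to\infty$ and $0\leq s\leq1$,
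$$A(n+s)\geq A(n)-o(Z(n)),\qquad\Tc(n+1)\leq e^{-3/2}\Tc(n)+3C_1A(n)+o(Z(n)).$$
Fix $C_2$ such that $e^{-3/2}+3C_1/C_2<e^{-5/4}$. If $\Tc(n)>C_2A(n)$ for all large $n$, then $Z(n)\lesssim e^{-5n/4}$. This is impossible, because $u\geq c$ near $(X,T)$ gives $\Ic\gtrsim e^{-\tau}$. So $\Tc(n)\leq C_2A(n)$ for arbitrarily large $n$. By the two inequalities above, this bound passes from $n$ to $n+1$. Thus $0<Z\lesssim A$ for all large $\tau$.

\textbf{Step 2} \emph{The unstable modes.} Let $\delta>0$, and suppose that $|\kappa|\geq\delta|\mu|$ at a sufficiently large time. Then $Z\leq C(\delta)|\kappa|$ at that time. By Lemma \ref{step}, one unit of time later $|\kappa|$ has at least doubled, and still $|\kappa|\geq\delta|\mu|$. Iterating contradicts the boundedness of $\kappa$. So $\kappa=o(|\mu|)$ and $Z\approx|\mu|$. The assertions on $\e$, $\Ic$ and $m$ follow from Lemma \ref{step}, \eqref{rough} and \eqref{defZ}.

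\textbf{Step 3} \emph{Higher moments.} The function $e^{-\tilde V}$ is admissible, with quartic part $\omega_k^{-1}|y|^4$, and $\Ls e^{-\tilde V}=-\Delta\tilde Ve^{-\tilde V}$. So $Y=\int e^{-\tilde V}w$ satisfies $Y'\leq-\frac12Y+CQ+o(\e^2)$. Therefore $Y(\tau+1)\leq e^{-1/2}Y(\tau)+o(\e^2)$. Since $Y\lesssim\e^2$ and $\e$ varies slowly, $Y=o(\e^2)$. For each $\delta>0$ we have $d^3\la z\ra^{-5}\leq\delta d^2\la z\ra^{-4}+C(\delta)e^{-\tilde V}$, hence $\int d^3\la z\ra^{-5}w=o(\e^2)$. So the integral of $w$ against a bounded family in $\Xc$ is $o(\e^2)$. We apply this to $p_j+g_j$ and to $h_j-g_j-\frac14\chi_j|z-a_j|^2$.
\end{proof}

\section{Control of the solution near the stationary states}\label{sec4}

We set $L=|\ln\e|$. By Proposition \ref{neutral}, $\e$ and $L$ are constant up to a factor $1+o(1)$ on time intervals of bounded length, and we use this freely. For a density $f$, let
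$$\Ec(f)=\frac12\int f\Phi_f,\qquad\Fc(f)=\int f\ln f-\Ec(f),\qquad D(f)=\int f|\nabla\ln f-\nabla\Phi_f|^2.$$
Since $\int|y|U_\nu=4\pi^2\nu$, we define the scale of $f$, and its distance to the stationary state, by
$$\nu(f)=\frac1{4\pi^2}\int|y|f,\qquad\dd(f)=\int|y|\,|f-U_{\nu(f)}|\leq8\pi^2\nu(f).$$
We write $\nu_k=\nu(f_k)$, so that $\nu_k\lesssim\e$. The following inequality is proved in the Appendix.

\begin{proposition}[Stability of the stationary state]\label{stab}
For each $\sigma\in(0,1)$ there is $C_\sigma$ with the following property. Let $0<\e\leq1/C_\sigma$, and let $f\geq0$ satisfy $\sqrt f\in C_c^\infty(B(0,\frac12))$, $|\int f-8\pi|\leq\e$, $\int yf=0$ and $\int|y|^2f\leq\e^2$. Then
$$\max\big(\Fc(f)-\Fc(U),\,\dd(f)\big)\leq C_\sigma\big(D(f)+\e^{2-\sigma}\big).$$
\end{proposition}

By \eqref{sizes} it applies to $f_k$, with a multiple of $\e$ in place of $\e$. We also use the sharp logarithmic Hardy-Littlewood-Sobolev inequality \cite{CLo,Bec}. For bounded, compactly supported $f\geq0$ of mass $M_f$,
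\begin{equation}\label{HLS}
\Ec(f)\leq\frac{M_f}{8\pi}\Big(\int f\ln f+M_f\Big(1+\ln\frac\pi{M_f}\Big)\Big).
\end{equation}
For $M_f=8\pi$ it reads $\Fc(f)\geq8\pi(\ln8-1)=\Fc(U)$.

\subsection{Free energy estimate}
We fix $k$ and drop it from the notation. With $w$ evaluated at $a_k+y$, the function $f=f_k$ solves
\begin{equation}\label{eqf}
\pa_\tau f=\nabla\cdot(\nabla f-f\nabla\Phi_f-f\mathbf b)+G,\qquad\mathbf b=\nabla\Phi_{w-f}+\tfrac12(a_k+y)-a_k',
\end{equation}
where
\begin{equation}\label{eqG}
\int G\psi=\int w\Big[2\nabla\chi\cdot\nabla\psi+\big(\Delta\chi+\nabla\chi\cdot(\nabla\Phi_f+\mathbf b)\big)\psi\Big].
\end{equation}
By Lemma \ref{epsreg}, $w$ is bounded for $r_0/2\leq|y|\leq4r_0$. So $\Phi_f$ and $\nabla\Phi_f$ are bounded on the support of $\nabla\chi$. On that set $w$ has mass $o(\e^2)$, by \eqref{sizes}. Also $\mathbf b$ is bounded on $B(0,2r_0)$ and harmonic on $B(0,r_0)$, so $|\mathbf b(y)-\mathbf b(0)|\lesssim|y|$. Differentiating \eqref{centre} gives $\int f\mathbf b=-\int Gy=o(\e^2)$. Hence
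\begin{equation}\label{boundb}
|\mathbf b(y)|\lesssim|y|+\e\qquad\text{for }|y|\leq2r_0.
\end{equation}

\begin{lemma}[Dissipation]\label{dissip}
Let $\sigma\in(0,1)$. At every large time $\tau$ at which $\nu\geq\e L^{-2}$, we have $\int_{\tau-2}^\tau D(f)\leq C_\sigma\e^{2-\sigma}$.
\end{lemma}

\begin{proof}
\textbf{Step 1} \emph{Upper bound for the free energy.} We test \eqref{eqf} with $\psi=1+\ln f-\Phi_f$. By \eqref{boundb} the term with $\mathbf b$ is $O(\e\sqrt D)$. Since $|\nabla\chi|+|\Delta\chi|\lesssim\sqrt\chi$, the first term in \eqref{eqG} is $O(\e\sqrt D)$ as well. The second is bounded by the integral of $w(1+|\ln w|)$ over the support of $\nabla\chi$. There $w|\ln w|\lesssim Lw+\e^2$, since $w$ is bounded. Hence, at all large times,
\begin{equation}\label{Fprime}
\frac d{d\tau}\Fc(f)\leq-\frac12D+C\e^2L.
\end{equation}
By Proposition \ref{stab}, the right-hand side is at most $-c_\sigma(\Fc(f)-\Fc(U))+C_\sigma\e^{2-\sigma}$ with $c_\sigma>0$. As $\e$ varies slowly, Gronwall's lemma gives $\Fc(f)\leq\Fc(U)+C_\sigma\e^{2-\sigma}$ at all large times. In view of \eqref{Fprime}, it remains to prove that
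\begin{equation}\label{Flow}
\Fc(f)\geq\Fc(U)-C\e^2L^5\qquad\text{whenever }\nu\geq\e L^{-2}.
\end{equation}

\textbf{Step 2} \emph{Small squares have subcritical mass.} Let $\square$ be a square of side $\e^2$, and let $\beta$ be the mass of $f$ outside it. Then $\int_{\square^c}|y|f\lesssim\e\sqrt\beta$. By \eqref{centre}, $\int_\square|y|f\leq|\int_\square yf|+C\e^2\lesssim\e\sqrt\beta+\e^2$. So $\nu\geq\e L^{-2}$ forces $\beta\gtrsim L^{-4}$. Since $|m|\lesssim\e^2$, we get $\int_\square f\leq8\pi(1-cL^{-4})$.

\textbf{Step 3} \emph{Lower bound for the free energy.} Let $S=\int f\ln_+f=\int f\ln f+O(1)$. Take a grid of mesh $\e^2$, translated uniformly at random. Two points at distance at most $\e^3$ lie in the same square with probability at least $1-2\e$. Pairs at a larger distance contribute at most $CL$ to $\Ec(f)$. Applying \eqref{HLS} in each square, we get
$$(1-2\e)(\Ec(f)-CL)\leq\mathbb E\sum_\square\Ec(f1_\square)\leq(1-cL^{-4})S+C.$$
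Thus $\Fc(f)\geq\frac c2L^{-4}S-CL$. So either $\Fc(f)\geq\Fc(U)$, or $S\lesssim L^5$. In the second case \eqref{HLS} gives $\Fc(f)\geq\Fc(U)-C|m|(1+S)$. This proves \eqref{Flow}.
\end{proof}

\begin{lemma}[Nearby good times]\label{good}
Let $0<\sigma\leq\frac1{10}$, and suppose that $\nu\geq\e L^{-2}$ at some time in $[\tau,\tau+1]$. Then there is $\tau_1\in[\tau-\e^{2\sigma},\tau]$ such that
$$\dd(f(\tau_1))\leq C_\sigma\e^{2-3\sigma},\qquad\Big|\int\psi\,(f(\tau)-f(\tau_1))\Big|\leq C_\sigma\e^{1+\sigma/2}$$
for all $1$-Lipschitz $\psi$ with $\psi(0)=0$. In particular $|\nu(\tau)-\nu(\tau_1)|\leq C_\sigma\e^{1+\sigma/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{dissip}, $\int_{\tau-1}^\tau D\leq C_\sigma\e^{2-\sigma}$. Choose $\tau_1$ with $D(\tau_1)\leq C_\sigma\e^{2-3\sigma}$, and apply Proposition \ref{stab}. By \eqref{eqf}--\eqref{boundb}, $|\frac d{d\tau}\int\psi f|\lesssim\sqrt D+\e$. We integrate on $[\tau_1,\tau]$ and use the Cauchy-Schwarz inequality.
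\end{proof}

\subsection{Estimates in the middle range}

\begin{lemma}[Second moment outside the core]\label{neck}
Uniformly for $0<\delta\leq1$,
$$\int_{|y|\geq\delta}|y|^2f(\tau_1)\leq C\ln\frac2\delta\;\sup_{[\tau_1-1,\tau_1]}\nu^2+o(\e^2).$$
\end{lemma}

\begin{proof}
For $\tau\in[\tau_1-1,\tau_1]$, let $s=\delta^2+\tau_1-\tau$ and $\psi=|y|^4/(|y|^2+s)$. By \eqref{six}, $(\pa_\tau+\Ls_0)\psi\leq0$. By \eqref{eqf},
$$\frac d{d\tau}\int\psi f=\int\Big[(\pa_\tau+\Ls_0)\psi+\Big(\mathbf b-\frac{m_k}{2\pi}K\Big)\cdot\nabla\psi\Big]f+\Nc(\psi,f)+\int G\psi.$$
We have $|y||\nabla\psi|\lesssim\psi$, $|\nabla\psi|\lesssim|y|^2/\sqrt s$, $|\nabla\psi|\lesssim|y|$ and $|\nabla^2\psi|\lesssim|y|^2/s$. So \eqref{boundb}, \eqref{kernel} and \eqref{eqG} give
$$\frac d{d\tau}\int\psi f\leq C\int\psi f+\frac{C\e^3}{\sqrt s}+\frac{C\nu^2}s+o(\e^2).$$
At time $\tau_1-1$, $\int\psi f\leq\int|y|^4f=o(\e^2)$ by \eqref{sizes}. At time $\tau_1$, $\psi\geq|y|^2/2$ for $|y|\geq\delta$. We conclude by Gronwall's lemma.
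\end{proof}

\begin{proposition}[The moments determine the scales]\label{scale}
For each $k$, $\mu_k=4\pi L\nu_k^2+o(\e^2)$.
\end{proposition}

\begin{proof}
Suppose first that Lemma \ref{good} applies at time $\tau$. Let $\delta=\e^{4\sigma}$ and $\bar\nu=\nu(\tau_1)\lesssim\e$. Then
\begin{equation}\label{core}
\int_{|y|\leq\delta}|y|^2f(\tau_1)=\int_{|y|\leq\delta}|y|^2U_{\bar\nu}+O(\delta\,\dd(f(\tau_1)))=16\pi\bar\nu^2\ln\frac\delta{\bar\nu}+O(\bar\nu^2)+o(\e^2).
\end{equation}
The left-hand side is $O(\e^2)$. Taking $\sigma=\frac1{10}$, we get $\nu(\tau)^2\lesssim\e^2/L$. This bound is trivial when Lemma \ref{good} does not apply, so it holds at all large times.

It follows that $\bar\nu^2(1+|\ln(\e/\bar\nu)|)=o(\e^2)$. For any small $\sigma$, \eqref{core} and Lemma \ref{neck} now give
$$I_k(\tau_1)=16\pi L\nu(\tau)^2+O(\sigma\e^2)+o(\e^2),$$
where the constant in the $O$ does not depend on $\sigma$. By \eqref{sizes} and Lemma \ref{step}, $I_k(\tau_1)=4\mu_k(\tau)+o(\e^2)$. As $\sigma$ is arbitrary, the claim follows in this case.

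Otherwise $\nu<\e L^{-2}$ on $[\tau,\tau+1]$. Lemma \ref{neck} with $\delta=\e^2$ gives $I_k(\tau+1)=o(\e^2)$. Then $\mu_k(\tau)$ and $L\nu(\tau)^2$ are both $o(\e^2)$.
\end{proof}

\subsection{Modulation equations}

\begin{lemma}[Modulation equations]\label{mod}
Let $q_k=\nu_k^2$. There is a function $\varpi_0\geq0$ with $\int_\tau^{\tau+1}\varpi_0\lesssim L^{-3}$ such that, with $\varpi=\varpi_0+|\nabla\Wc(a)|$, we have $|a'|\lesssim\varpi$ and
\begin{align}
\mu'&=-8E\omega^{-1}q+O(\varpi\e^2),\label{mod1}\\
\theta_j'&=-\mu_j+2\pi q_j\ln\frac1{q_j}+2\pi\sum_kb_{jk}q_k+O(\varpi\e^2).\label{mod2}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi=l|y|^4\ln|y|+c|y|^4+|y|^2y\cdot Ay$ with $A$ traceless. By \eqref{kernel},
$$|\tilde H_\psi(y,y')|\lesssim|y||y'|\big(1+|\ln\max(|y|,|y'|)|\big).$$
This is integrable against $U_\nu\otimes U_\nu$, and the bound is uniform if $\psi$ is cut off at a large radius. Since $\nabla\Phi_{U_\nu}=-4y/(\nu^2+|y|^2)$, dominated convergence gives
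$$\Nc(\psi,U_\nu)=\int\nabla\psi\cdot(\nabla\Phi_{U_\nu}+4K)U_\nu=\int\frac{4\nu^2\,y\cdot\nabla\psi}{|y|^2(\nu^2+|y|^2)}U_\nu=64\pi\nu^2\Big(c+l\ln\nu+\frac34l\Big).$$
We used $\int\frac{|y|^2}{1+|y|^2}U=4\pi$ and $\int\frac{|y|^2\ln|y|}{1+|y|^2}U=2\pi$.

Pairs with $\max(|y|,|y'|)\notin[\e^4,\e^{-4}]$ contribute $O(\e^4)$ to $\Nc(\psi,f_k)$ and to $\Nc(\psi,U_{\nu_k})$. For the other pairs the logarithm is $O(L)$. Hence
$$|\Nc(\psi,f_k)-\Nc(\psi,U_{\nu_k})|\lesssim L\nu_k\dd(f_k)+\e^4.$$
Set $\varpi_0=\e^{1/5}+L\e^{-2}\sum_k\nu_k\dd(f_k)$. Lemma \ref{moment}, applied to $h_j$ and $p_j$, gives \eqref{mod1} and \eqref{mod2}, because $64\pi c_{jk}=-8E_{jk}/\omega_k$. Lemma \ref{centres} gives $|a'|\lesssim\varpi$.

At the times when $\nu_k<\e L^{-2}$, we have $\nu_k\dd(f_k)\lesssim\e^2L^{-4}$. If $[\tau,\tau+1]$ contains other times, we apply Lemma \ref{dissip} at the last of them, with $\sigma=\frac12$. By Proposition \ref{stab}, the integral of $\nu_k\dd(f_k)$ over these other times is $O(\e^{5/2})$. This proves the bound on $\varpi_0$.
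\end{proof}

\subsection{Proof of Theorem \ref{th1}}
With $v=v(a(\tau))$ from Lemma \ref{positive}, we set
$$P=\frac{v\cdot\mu}{2\pi},\qquad\Theta=\frac{v\cdot\theta}{2\pi},\qquad\bar q=v\cdot q,\qquad\ell=\ln\frac1P.$$
By Proposition \ref{scale}, $\mu_j\geq-o(\e^2)$. Since $v_j\gtrsim1$, we have $P\approx\e^2$, and then
\begin{equation}\label{Pq}
\ell=2L+O(1),\qquad P=(1+o(1))\,\ell\,\bar q,\qquad\Theta=o(P).
\end{equation}
By \eqref{mod1}, $P'=-2\tilde\Gamma\bar q+O(\varpi P)$. That is,
\begin{equation}\label{ell}
\ell'=2\tilde\Gamma\frac{\bar q}P+O(\varpi)=\frac{2\tilde\Gamma+o(1)}\ell+O(\varpi).
\end{equation}

\textbf{Step 1} \emph{Convergence of the configuration.} Let $\bar\Wc=\Wc(a)-\Wc_*$. The function $\Wc$ is analytic, and the limit set of $a$ is a compact set of critical points at level $\Wc_*$. So the \L ojasiewicz inequality \cite{Loj} gives $\vartheta\in(0,\frac12]$ such that $|\bar\Wc|^{1-\vartheta}\lesssim|\nabla\Wc(a)|$ for large $\tau$. By Lemma \ref{centres} and \eqref{sizes}, $\bar\Wc'\geq\frac12|\nabla\Wc|^2-C\e$. Consider the bounded function $\Xi=\int_0^{\bar\Wc}(|s|+\e)^{\vartheta-1}ds$. Using $|\e'|\lesssim\e$ and $(|\bar\Wc|+\e)^{1-\vartheta}\lesssim|\nabla\Wc|+\e^{1/2}$, we get
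\begin{equation}\label{Xi}
\Xi'\geq\frac{|\nabla\Wc|^2}{2(|\bar\Wc|+\e)^{1-\vartheta}}-C\e^\vartheta\geq c|\nabla\Wc|-C\e^\vartheta.
\end{equation}
For a large constant $C_3$, the function $\hat\ell=\ell+C_3\Xi$ therefore satisfies $\hat\ell'\geq c/\ell-C\varpi_0-C\e^\vartheta$. So $\hat\ell(\tau+1)-\hat\ell(\tau)\gtrsim1/\hat\ell(\tau)$, and $\ell\gtrsim\sqrt\tau$. Then $\varpi_0$ and $\e^\vartheta$ are integrable, and by \eqref{Xi} so is $|\nabla\Wc(a)|$. Using \eqref{ell} again, we obtain
\begin{equation}\label{integrable}
\int^\infty\varpi\,d\tau<\infty,\qquad\ell\approx\sqrt\tau.
\end{equation}
In particular $a(\tau)$ converges to a critical point $a^*$.

\textbf{Step 2} \emph{Ratios of the scales.} In this step $E$, $\omega$ and $v$ are evaluated at $a^*$. By \eqref{mod1} and Proposition \ref{scale}, $x=\omega^{-1/2}\mu$ solves
$$x'=-\frac2{\pi L}\,\omega^{-1/2}E\omega^{-1/2}x+o\Big(\frac{|x|}L\Big)+O(\varpi|x|).$$
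The least eigenvalue of this symmetric matrix is simple, with unit eigenvector $\omega^{1/2}v$. The component of $x$ along it is $x_1=v\cdot\mu\approx|x|$. If $x^\perp$ is the orthogonal component, the bounded ratio $\rho=|x^\perp|/x_1$ satisfies $\rho'\leq-c\rho/L+o(1/L)+C\varpi$. By \eqref{integrable}, $\rho\to0$. With Proposition \ref{scale} this gives
\begin{equation}\label{ratios}
q_j/\bar q\to\omega_jv_j>0.
\end{equation}
We define, at $a^*$,
$$c_*=\sum_{j,k}v_jb_{jk}\omega_kv_k-\sum_j\omega_jv_j^2\ln(\omega_jv_j),\qquad C_j(a^*)=\big(\omega_jv_j\,e^{c_*-1}\big)^{1/2}.$$
At a critical point $\tilde V=V_a$, so these numbers do not depend on the cut-off.

\textbf{Step 3} \emph{Integration of the modulation equations.} By \eqref{Pq}, $\ln(1/\bar q)=\ell+\ln\ell+o(1)$. So \eqref{mod2} and \eqref{ratios} give
$$\Theta'=-P+\bar q\,(\ell+\ln\ell+c_*+o(1))+O(\varpi P).$$
We combine this with \eqref{ell}:
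$$\ell'(\ell+\ln\ell+c_*)=2\tilde\Gamma+2\tilde\Gamma\frac{\Theta'}P+o\Big(\frac1\ell\Big)+O(\varpi\ell).$$
By \eqref{integrable}, the integrals of the last two terms over $[\tau_0,\tau]$ are $o(\sqrt\tau)$. Since $\Theta=o(P)$, the same is true of
$$\int_{\tau_0}^\tau\tilde\Gamma\frac{\Theta'}P=\Big[\tilde\Gamma\frac\Theta P\Big]_{\tau_0}^\tau-\int_{\tau_0}^\tau\frac\Theta P(\tilde\Gamma'+\tilde\Gamma\ell').$$
Also $\tilde\Gamma-\Gamma$ is integrable in time. Therefore $\frac12\ell^2+\ell\ln\ell+(c_*-1)\ell=2\int_{\tau_0}^\tau\Gamma+o(\sqrt\tau)$, that is,
$$(\ell+\ln\ell+c_*-1)^2=4\int_{\tau_0}^\tau\Gamma+o(\sqrt\tau).$$
Taking square roots, $\ln(1/\bar q)=2(\int_{\tau_0}^\tau\Gamma)^{1/2}+1-c_*+o(1)$. With $\lambda_j=\nu_j\sqrt{T-t}$ and \eqref{ratios}, this is \eqref{lawgen}.

The function $\tilde\Gamma$ is smooth and invariant under rotations. So \eqref{lawpure} holds as soon as
\begin{equation}\label{orbit}
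\text{the distance from }a(\tau)\text{ to the rotation orbit of }a^*\text{ is }O(|\nabla\Wc(a(\tau))|),
\end{equation}
because $\Gamma(a(\tau))-\Gamma(a^*)$ is then integrable. Nondegeneracy implies \eqref{orbit}. For $N=1$ we have $\Wc=\frac14|a_1|^2$. For $N=2$ we have $\Wc=\frac18|a_1+a_2|^2+\frac18|a_1-a_2|^2-4\ln|a_1-a_2|$. In both cases all critical points are nondegenerate. For $N=1$, \eqref{one} gives $\Gamma=\frac12$ and $C_1(0)^2=4e^{-\gamma-2}$, which is \eqref{law1}.

\textbf{Step 4} \emph{The profile.} Now $\nu_k\approx\e L^{-1/2}$, so Lemma \ref{good} applies at all large times. We use it with $\sigma=\frac1{10}$ and the test functions $\nu_k(\psi(y/\nu_k)-\psi(0))$, where $\psi\in C_c^\infty$ and $\nu_k=\nu_k(\tau)$. All errors are $o(\nu_k)$. Hence $\lambda_k^2u(x_k+\lambda_k\cdot,t)\to U$ vaguely. By \eqref{lip} and Lemma \ref{epsreg}, these rescaled solutions are locally bounded on a backward time interval of fixed length. By parabolic regularity the convergence is locally uniform.

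For small $r$, the mass of $u(t)$ in $B(X,r)$ tends to $8\pi N+\int_{B(X,r)}u^*$. In the limit, the discs $B(x_k,R\lambda_1)$ carry $8\pi N-O(R^{-2})$ of it. So $\limsup\|\tilde u\|_{L^1(B(X,r))}\leq\int_{B(X,r)}u^*$. With Proposition \ref{quant} and tightness, this gives $\tilde u\to u^*$ in $L^1$. Finally, take $r$ small and $R$ large. The mass of $u$ in $B(X,2r)$ outside these discs is then eventually below $\epsilon_*$. By Lemma \ref{epsreg}, $\lambda_1^2u\lesssim R^{-2}$ on $B(X,r)\setminus\bigcup_kB(x_k,2R\lambda_1)$. Letting $R\to\infty$ gives $\lambda_1^2\|\tilde u\|_{L^\infty(B(X,r))}\to0$. \qed

\section{Stable blowup and collisions}\label{sec5}

\begin{lemma}[Supercritical atoms]\label{atom}
Let $u_0^n\geq0$ have bounded masses and converge vaguely to a measure with an atom of mass larger than $8\pi$. Then $T(u_0^n)\to0$.
\end{lemma}

\begin{proof}
Zooming in on the atom at scales that tend to zero slowly, we may assume that the limit is $m\delta_0$ with $m>8\pi$. Take $\psi$ as in \eqref{virial}. By \eqref{lip} and the continuity of $\mathcal R_\psi$, there are $c,t_0>0$ such that $\frac d{dt}\int\psi u^n\leq-c$ for large $n$ and $t<\min(t_0,T(u_0^n))$. Since $\int\psi u^n\geq0$ and $\int\psi u_0^n\to0$, the claim follows.
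\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We have $8\pi\sum N(X)=M-\int u^*<M$. So $M\leq16\pi$ implies $u_0\in\mathcal O$.

\textbf{Step 1} \emph{Continuity of $T$.} Let $u_0^n\to u_0$ in $\mathcal D$, with blowup times $T_n$ and $T$. Continuity of the flow gives $\liminf T_n\geq T$. Suppose that $T_n\geq T+\delta$ along a subsequence, for some $\delta>0$. By \eqref{lip}, $u^n(T)\to u(T)$ vaguely. Fix a blowup point $X$ of $u$. By Lemma \ref{atom}, $N(X)=1$. At this point $\mu=\e^2$, and \eqref{sizes} gives $m_1=(1+o(1))\e^2$ and $I_1=(4+o(1))\e^2$.

Choose $t_n\uparrow T$ so slowly that $\|u^n(t_n)-u(t_n)\|_{L^1}=o(\e_n^2)$, where $\e_n$ is the value of $\e$ at time $t_n$. Write $u^n$ in the variables \eqref{eqw} with $2T-t_n$ in place of $T$, and denote the resulting quantities by a hat. At time $t_n$,
$$\hat w(z)=2w(\sqrt2z)+o_{L^1}(\e_n^2),\qquad\hat a=a/\sqrt2+O(\e_n^2).$$
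The dilation preserves the mass and halves the second moment. So \eqref{sizes} gives, at that time,
$$\hat\mu=(1+o(1))\e_n^2,\qquad\hat\kappa=\big(\tfrac12+o(1)\big)\e_n^2,\qquad\hat Z\lesssim\e_n^2,\qquad\hat a=o(1).$$
Consider the next unit of parabolic time, during which $u^n$ exists. As long as $\hat\eta$ stays below a small constant, the centre is defined, $\hat Z\lesssim\e_n^2$ by Lemma \ref{step}, and $\hat a'=\hat a/2+o(1)$. These bounds give $\hat\eta=o(1)$, so by continuity they hold on the whole interval. At its end, Lemma \ref{step} gives $\hat\kappa-\hat\mu=(\frac e2-1+o(1))\e_n^2>0$. This contradicts \eqref{sign}. Hence $T_n\to T$.

\textbf{Step 2} \emph{Stability.} By Step 1 and \eqref{lip}, $u^n(T_n)\to u(T)$ against all test functions allowed in \eqref{weak}. The atoms of $u^n(T_n)$ have mass at least $8\pi$. So the following holds:
\begin{equation}\label{usc}
\begin{gathered}
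\text{the blowup points of }u^n\text{ approach }\Sc,\text{ and for large }n\\
\text{the multiplicities of those near }X\in\Sc\text{ add up to at most }N(X).
\end{gathered}
\end{equation}
Since $u^n$ has at least one blowup point, $\mathcal O$ is open and $X$ is continuous on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\mathcal D_N$ be the convex set of nonnegative $C_c^\infty$ data of mass $M$ that are invariant under the rotation of angle $2\pi/N$. For such data $\sum N(X)\leq N$, because $u^*>0$ and $M\leq8\pi(N+1)$. The set $\Sc$ is invariant under the rotation, and so is the limit configuration at the origin if $0\in\Sc$. Hence exactly one of the following holds:
\begin{itemize}
\item[(A)] $0\notin\Sc$;
\item[(B)] $\Sc=\{0\}$ and $N(0)=1$;
\item[(C)] $\Sc=\{0\}$, $N(0)=N$, and $a^*$ is a regular $N$-gon centred at $0$.
\end{itemize}
By \eqref{usc}, (A) and (B) define open subsets of $\mathcal D_N$. Radial data satisfy (B). Consider data that concentrate at the vertices of a fixed regular $N$-gon, with mass $M/N>8\pi$ at each. Their blowup times tend to $0$, by Lemma \ref{atom}. By \eqref{lip}, their mass near the origin at the blowup time tends to $0$, so they eventually satisfy (A). Since $\mathcal D_N$ is connected, some datum satisfies (C).

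For this datum the centres, being unique, form a regular $N$-gon of some radius $s(\tau)$. We compute $|\nabla_{a_j}\Wc|=|\frac s2-\frac{2(N-1)}s|$. So $s\to2\sqrt{N-1}$ and \eqref{orbit} holds, which gives \eqref{lawpure}.
\end{proof}

\appendix
\section{Stability of the stationary state}

We prove Proposition \ref{stab}. It is enough to take a sequence of pairs $(f,\e)$ that satisfy the hypotheses with $\e\to0$, and to prove the inequality along a subsequence with a uniform constant. We omit the index, write $D=D(f)$ and $B_R=B(0,R)$, and set $s=\sigma/8$.

\textbf{Step 1} \emph{Compactness.} Let $J=4\int|\nabla\sqrt f|^2$. From $2\int f=-\int y\cdot\nabla f$ we get $J\gtrsim\e^{-2}$. The kernel of $\Ec$ is nonnegative on the support of $f$, so $\Fc(f)\leq\int f^2\lesssim J$ by the Gagliardo-Nirenberg inequality. Also $\dd(f)\lesssim1$. So we are done if $D\gtrsim J$ along a subsequence, and we assume $D/J\to0$.

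Let $F=\lambda^2f(\xi+\lambda\,\cdot)$ with $\lambda=J^{-1/2}$. Then $\sqrt F$ is bounded in $H^1$, and
$$D(F)=1-2\int F^2+\int F|\nabla\Phi_F|^2\to0.$$
So $\sqrt F$ does not tend to $0$ in $L^4$, and for suitable $\xi$ it converges weakly in $H^1$ to some $\sqrt{F_\infty}\neq0$. Then $F\to F_\infty$ in $L^p_{\rm loc}$ for all finite $p$, and $\nabla\Phi_F\to\nabla\Phi_{F_\infty}$ locally uniformly. Hence $2\nabla\sqrt{F_\infty}=\sqrt{F_\infty}\nabla\Phi_{F_\infty}$. It follows that $F_\infty>0$ and $-\Delta\ln F_\infty=F_\infty\in L^1$. By Chen-Li \cite{CLi}, the only solutions of this equation are the $U_{\lambda,\xi}$.

We change $(\lambda,\xi)$ so that $F_\infty=U$. The masses converge to $8\pi$ and $F$ is bounded in $L^4$, so $F\to U$ in $L^1\cap L^2$. Let $Z_0=\frac{1-|x|^2}{1+|x|^2}$ and $Z_i=\frac{2x_i}{1+|x|^2}$ for $i=1,2$. The functions $UZ_i$ span the tangent space at $U$ to the family of stationary states. By the implicit function theorem, a further small change of parameters ensures that
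\begin{equation}\label{orth}
\int(F-U)UZ_i=0,\qquad i=0,1,2.
\end{equation}
We have $\lambda+|\xi|\lesssim\e$ and $D(F)=\lambda^2D$, and $F$ is supported in $B_{1/\lambda}$.

\textbf{Step 2} \emph{A Hardy inequality.} Let $\phi=\Phi_{F-U}+c$ and $g=(Fe^{-\phi}/U)^{1/2}$, with $c$ chosen so that $g$ has mean $1$ on $B_1$. Since $\ln U-\Phi_U=\ln8$,
$$4\int|\nabla g|^2Ue^\phi=\lambda^2D.$$
We have
\begin{equation}\label{pot}
\phi(x)-\phi(0)=-\frac1{2\pi}\int\ln\frac{|x-x'|}{|x'|}\,(F-U)(x')\,dx'.
\end{equation}
Apart from two logarithmic singularities, which are bounded in $L^2$, this kernel is $O(\ln(2+|x|))$. Hence $|\phi-\phi(0)|\leq o(1)\ln(2+|x|)$. The normalisation of $g$ then gives $\phi(0)\to0$. In particular $e^{|\phi|}\lesssim\la x\ra^s$.

Since $\ln|x|\in BMO$, the $BMO$ norm of $\phi$ is $O(\|F-U\|_{L^1})=o(1)$. For dyadic $R\geq1$, write $[\,\cdot\,]_R$ for the mean on $B_R$. Then $|[\phi]_{2R}-[\phi]_R|=o(1)$, and $[e^{4|\phi-[\phi]_R|}]_R\lesssim1$ by the John-Nirenberg inequality. The Sobolev-Poincar\'e and H\"older inequalities give
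$$\big[|g-[g]_R|^8\big]_R^{1/8}\lesssim R\big[|\nabla g|^{8/5}\big]_R^{5/8}\leq R\big[|\nabla g|^2e^\phi\big]_R^{1/2}\big[e^{-4\phi}\big]_R^{1/8}\lesssim R^2e^{-[\phi]_R/2}\lambda\sqrt D.$$
The right-hand side grows geometrically in $R$. Summing over smaller dyadic radii, we may replace $[g]_R$ by $[g]_1=1$. Let $\zeta=(g-1)\sqrt{Ue^\phi}$. Applying H\"older's inequality on each dyadic annulus and summing, we get
\begin{equation}\label{zeta}
\int_{B_R}\zeta^4\lesssim R^2(\lambda^2D)^2\qquad\text{for all }R\geq1.
\end{equation}

\textbf{Step 3} \emph{The Liouville equation.} We have
$$-\Delta\phi=F-U=U(e^\phi-1)+\Omega,\qquad\Omega=2\zeta\sqrt{Ue^\phi}+\zeta^2,$$
and $\Omega=-Ue^\phi$ outside $B_{1/\lambda}$. Let $\|\Omega\|_*=\|\la x\ra^{-1/2}\Omega\|_{L^1}+\|\Omega\|_{L^2}$. Summing \eqref{zeta} over dyadic annuli gives
\begin{equation}\label{Omega}
\|\Omega\|_{L^1(B_R)}\lesssim R^s\lambda\sqrt D+R^2\lambda^2D,\qquad\|\Omega\|_*\lesssim\lambda\sqrt D+\lambda^{1/2}D+\lambda^2.
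\end{equation}
Set $n=\|F-U\|_*+|\phi(0)|$, which tends to $0$. The kernel in \eqref{pot} is $O(|x|/|x'|)$ for $|x'|\geq2\la x\ra$. So, apart from its two singularities, it is $O(\la x\ra^{3/4}\la x'\ra^{-1/2})$ everywhere. Hence
\begin{equation}\label{phin}
|\phi|\lesssim n\la x\ra^{3/4},\qquad U|e^\phi-1|\lesssim n\la x\ra^{-3}.
\end{equation}

We claim that $n\lesssim\|\Omega\|_*$. Otherwise $\|\Omega\|_*/n\to0$ along a subsequence. Then $\phi/n$ is bounded in $H^2_{\rm loc}$, and we may assume that it converges locally uniformly to some $\phi_\infty$. By \eqref{phin}, $(F-U)/n\to U\phi_\infty$ for $\|\cdot\|_*$. So
$$\Delta\phi_\infty+U\phi_\infty=0,\qquad|\phi_\infty|\lesssim\la x\ra^{3/4},\qquad\|U\phi_\infty\|_*+|\phi_\infty(0)|=1.$$
In the $k$-th angular mode, the solution that is regular at the origin is $r^k\frac{k+1+(k-1)r^2}{1+r^2}$. It grows like $r^k$ if $k\geq2$. So $\phi_\infty$ is a combination of the $Z_i$, and \eqref{orth} forces $\phi_\infty=0$. This contradiction proves the claim. With \eqref{Omega} and \eqref{phin}, we get for $1\leq R\leq1/\lambda$,
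\begin{equation}\label{L1}
\|F-U\|_{L^2}+\|F-U\|_{L^1(B_R)}\lesssim\lambda^{1-s}\sqrt D+(\lambda^{1/2}+R^2\lambda^2)D+\lambda^2.
\end{equation}

\textbf{Step 4} \emph{The distance.} Take $R=1/\lambda$ in \eqref{L1}. The tail of $U_{\lambda,\xi}$ outside $B(\xi,1)$ has first moment $O(\lambda^2)$. Hence $\int|y||f-U_{\lambda,\xi}|\lesssim D+\lambda^{2-2s}$. Since $\int yf=0$, the same bound holds for $|\xi|$. Now
$$\int|y||U_{\lambda,\xi}-U_\lambda|\lesssim|\xi|,\qquad4\pi^2|\nu-\lambda|\leq\int|y||f-U_\lambda|,\qquad\int|y||U_\lambda-U_\nu|\lesssim|\nu-\lambda|.$$
So $\dd(f)\lesssim D+\e^{2-\sigma}$.

\textbf{Step 5} \emph{The free energy.} Take $R=\lambda^{s-1}$, and split $f=f_{\rm in}+f_{\rm ex}$ along the circle $|y-\xi|=\lambda R$. As the kernel of $\Ec$ is nonnegative,
$$\Fc(f)\leq\Fc(f_{\rm in})+\int f_{\rm ex}\ln f_{\rm ex}.$$
By $F\leq2Ue^\phi+2\zeta^2$ and \eqref{zeta},
$$\int f_{\rm ex}\ln f_{\rm ex}\leq2\int f_{\rm ex}^{3/2}\lesssim\|f_{\rm ex}\|_{L^2}=\lambda^{-1}\|F\|_{L^2(B_{1/\lambda}\setminus B_R)}\lesssim\lambda^{2-4s}+D.$$
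For the inner part, let $\rho=F1_{B_R}-U$, which tends to $0$ in $L^1\cap L^2$. By scaling, $\Fc(f_{\rm in})=\Fc(U+\rho)+O(|\ln\lambda|\|\rho\|_{L^1})$. Moreover
$$\Fc(U+\rho)-\Fc(U)=\int(U+\rho)\ln\frac{U+\rho}U+\ln8\int\rho-\frac12\int\rho\,\Phi_\rho.$$
The first integrand is at most $2|\rho|$ where $\rho\leq U$, and at most $C\rho^2+C|\rho|\ln(2+|x|)$ elsewhere. So the right-hand side is at most $C\|\rho\ln(2+|x|)\|_{L^1}+C\|\rho\|_{L^2}$. By \eqref{L1}, and since $\rho=-U$ outside $B_R$,
$$\Fc(f_{\rm in})-\Fc(U)\lesssim|\ln\lambda|\,(\lambda^{2s}D+\lambda^{2-4s})\lesssim D+\lambda^{2-5s}.$$
Since $\lambda\lesssim\e$, this ends the proof of Proposition \ref{stab}. \qed

\end{document}
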